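\documentclass[a4paper,10pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\swapnumbers
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{nota}[subsection]{Notation}
\newtheorem{setup}[subsection]{}
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\renewcommand{\labelenumi}{\textup{(\alph{enumi})}}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ve}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vectw}{\mathfrak{X}^\omega(M)}
\newcommand{\Diffw}{\mathrm{Diff}^\omega(M)}
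\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Evol}{Evol}
\DeclareMathOperator{\evol}{evol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title{Real analytic vector fields on a compact manifold generate regular Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a Lie--Palais theorem without finite dimensionality. Every finitely generated Lie algebra of real analytic vector fields on a compact manifold is dense in the Lie algebra of a regular Lie group of real analytic diffeomorphisms. It suffices that the vector fields extend to a common complex neighbourhood. Charts are given by infinite products of exponentials.

We deduce that every closed Lie algebra of real analytic vector fields is the tangent Lie algebra of a group of diffeomorphisms, and that this group is an ascending union of regular Lie groups. It is itself a regular Lie group if the Lie algebra is transitive, complemented, or a singular foliation. For smooth vector fields the first two statements are false.
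\end{abstract}

\tableofcontents

\section*{Introduction and statement of results}

By the theorem of Lie and Palais \cite{Pal}, a finite dimensional Lie algebra of vector fields on a compact manifold $M$ comes from a Lie group acting on $M$. Two vector fields, however, will usually generate a Lie algebra of infinite dimension. Whether such Lie algebras belong to Lie groups is one of the fundamental problems of infinite dimensional Lie theory (see (FP2) and (FP7) in the introduction of \cite{Neeb}, and (FP5) for the corresponding problem on subgroups).

For smooth vector fields the answer is negative, by an observation going back to Omori \cite{Omo}. On the $2$-torus consider the Lie algebra generated by $\partial_x$ and $f(x)\partial_y$, where $f\neq0$ vanishes on an interval. The second component of each field in its closure vanishes over that interval. So the closure is not invariant under the flow of $\partial_x$, and no regular Lie group of diffeomorphisms can correspond to it. Kriegl and Michor point out in \cite[Section 7]{KMreg} that examples of this kind are not available for real analytic vector fields.

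From now on let $M$ be a compact real analytic manifold. Then $\Diffw$ is a Lie group modelled on the Silva space $\vectw$ of real analytic vector fields \cite{KM90}. Dahmen and Schmeding \cite{DS} proved that it is regular, and Gl\"ockner \cite{Glo} that it is even $L^1$-regular. As in these two papers, smoothness refers to Keller's $C^\infty_c$-calculus. We write $\delta h=h^{-1}h'$ for the left logarithmic derivative of a curve. A Lie group $H$ with Lie algebra $\fh$ is \emph{regular} \cite{Mil} if each $u\in C^\infty([0,1],\fh)$ equals $\delta h$ for a smooth curve $h=\Evol(u)$ with $h(0)=\one$, and $\evol(u):=h(1)$ depends smoothly on $u$.

Our main result shows that in the real analytic category there is no obstruction to integration.\bigskip

\textbf{Theorem A} \emph{Let $\fl\subseteq\vectw$ be a Lie subalgebra whose elements extend holomorphically to a common neighbourhood of $M$ in a complexification; for instance, let $\fl$ be finitely generated. Then there is a connected regular Lie group $H\subseteq\Diffw$, with smooth inclusion, whose Lie algebra $\fh$ is a Silva space containing $\fl$ as a dense subalgebra. Moreover, $\fh$ has a Schauder basis $(e_j)$ such that
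\[
\Phi\colon\fh\to H,\qquad \sum_jx_je_j\mapsto\exp(x_1e_1)\exp(x_2e_2)\exp(x_3e_3)\cdots
\]
is a local diffeomorphism at $0$.}\bigskip

Nothing is assumed about the orbits or singularities of $\fl$, and $\fl$ need not be defined by differential equations. The topology of $\fh$ may be finer than the one induced by $\vectw$. If $\dim\fl<\infty$, then $\fh=\fl$ and we recover the theorem of Lie and Palais in the analytic case.

For closed subalgebras, Theorem A leads to a Lie correspondence. It can be read as a version of Nagano's orbit theorem \cite{Nag} on the manifold $\Diffw$.\bigskip

\textbf{Theorem B} \emph{Let $\fk\subseteq\vectw$ be an arbitrary closed Lie subalgebra and put $K:=\evol(C^\infty([0,1],\fk))$.
\begin{enumerate}
\item $K$ is a subgroup of $\Diffw$. A smooth curve $h$ in $\Diffw$ through $\one$ lies in $K$ if and only if $\delta h$ takes its values in $\fk$. In particular, $\fk=\{X\mid\exp(\R X)\subseteq K\}$.
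\item $K$ is the union of connected regular Lie groups $H_1\subseteq H_2\subseteq\cdots$ with smooth inclusions, and $\fk$ is the union of their Lie algebras. Each smooth curve $[0,1]\to\Diffw$ with image in $K$ is a smooth curve in some $H_m$.
\end{enumerate}}\medskip

We show that the sequence $(H_m)$ is eventually constant under a linear topological condition on $\fk$, the Runge property of Definition \ref{def:runge}. This gives the following result.\bigskip

\textbf{Theorem C} \emph{Suppose that the closed subalgebra $\fk$ satisfies one of the following conditions.
\begin{enumerate}
\item It is transitive, i.e.\ it spans every tangent space of $M$.
\item It is complemented in $\vectw$ as a locally convex space.
\item It is a $C^\omega(M,\R)$-submodule, i.e.\ an analytic singular foliation.
\item It is the image of a continuous linear map defined on $C^\omega(M',\R^r)$, for some compact real analytic manifold $M'$.
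\end{enumerate}
Then $K$ is a regular Lie group with Lie algebra $\fk$ (in the induced topology). Its smooth curves are the smooth curves in $\Diffw$ with image in $K$.}\bigskip

A closed subgroup theorem follows (Corollary \ref{cor:closed}). For example, every closed subgroup of $\Diffw$ whose one-parameter subgroups span all tangent spaces is a regular Lie group. One question is left open: we do not know whether $K$ is a manifold modelled on $\fk$ when the Runge property fails.\bigskip

Earlier integration theorems require additional structure. Omori's Frobenius theorem \cite{Omo} applies in the presence of elliptic estimates. Leslie \cite{Les87,Les92} and Robart \cite{Rob} studied sufficient conditions for subalgebras to correspond to subgroups, and Abouqateb and Neeb \cite{AN} integrated locally exponential Lie algebras of vector fields. The latter class excludes already $\mathfrak X^\omega(\mathbb S^1)$. See \cite{Neeb,GN} for the general theory.

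The closest precursor of Theorem A is the work of Kamran and Robart \cite{KR01,KR04}. They integrate isotropy algebras of analytic Lie pseudogroups by countable products of exponentials, ordered according to the order of vanishing at a common fixed point. Products of exponentials as coordinates are classical (cf.\ \cite{WN}), and infinite factorisations of circle diffeomorphisms are studied in \cite{DP}.

In our global situation there is no fixed point and no given filtration. We order the factors by an analogue of frequency, which we construct inside $\fl$ in Section \ref{sec:completion}. The factors following $\exp(x_je_j)$ are then so close to $\one$ that they hardly move $e_j$. Hence the derivative of $\Phi$ differs from the identity by a smoothing operator, and the small divisors of the exponential function do not occur. A Newton iteration shows that $\Phi$ is locally onto (Section \ref{sec:coord}). We borrow several standard tools: Nagumo's norms, Ovsyannikov's estimate, the doubly orthogonal bases used by Mityagin and Vogt for power series spaces (cf.\ \cite{MV}), and the quadratic iteration of Kolmogorov, Nash and Moser.

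\section{The completion of a Lie algebra of analytic vector fields}\label{sec:completion}

In this section we construct the Lie algebra $\fh$ and the basis $(e_j)$ of Theorem A. The essential point is that both the bracket and the expansion in the basis lose arbitrarily little in one and the same scale of norms.

\begin{nota}
Let $n=\dim M\geq1$, $G=\Diffw$ and $\fg=\vectw$, with the bracket of the Lie algebra of $G$. Fix a complexification $M_\C$ with a Hermitian metric, and let $\norm{\cdot}_\infty$ be the supremum norm over $M$. Fix also an embedding $M\subseteq\R^{n'}$, so that vector fields and diffeomorphisms become maps $M\to\R^{n'}$. The inner product and norm of $L^2:=L^2(M,\R^{n'})$ are denoted by $\langle\cdot,\cdot\rangle$ and $\norm{\cdot}_0$. The letters $C,c$ denote positive constants which may change from line to line. The facts on Silva spaces which we use are collected in \ref{app:silva}.
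\end{nota}

We begin with the inequalities of Bernstein and Nikolskii in the form we need.

\begin{lem}\label{lem:bern}
For each open neighbourhood $W$ of $M$ in $M_\C$ there are $C,c>0$ with the following property. Let $a\geq1$ and let $X$ be a holomorphic vector field on $W$ with $\sup_W|X|\leq e^a$.
\begin{enumerate}
\item If $\norm X_\infty\leq1$, then $|X(z)|\leq Ce^{Ca\dist(z,M)}$ for $\dist(z,M)\leq c$, and $\norm X_{C^1(M)}\leq Ca$.
\item If $X|_M\in\fg$ and $\norm X_0\leq1$, then $\norm X_\infty\leq Ca^{n/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Use finitely many holomorphic charts taking $M$ to $\R^n$, and write $z=x+iy$ with $y\ne0$. For a fixed small $r>0$, the function $\zeta\mapsto X(x+\zeta ry/|y|)$ on the upper half of the unit disc is bounded by $C$ on the diameter and by $Ce^a$ on the arc. The harmonic measure of the arc at $i\tau$ is at most $2\tau$. The two constants theorem gives the first bound. Cauchy's estimate on balls of radius $c/a$ gives the second.

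(b) We may assume $s:=\norm X_\infty\geq1$. By (a), applied to $X/s$, we have $|X|\geq s/2$ on a ball of radius $c/a$ in $M$. Thus $s^2a^{-n}\leq C$.
\end{proof}

\begin{setup}[The scale of norms]\label{setup:scale}
Let $\fl$ be as in Theorem A. Choose an open neighbourhood $\Omega$ of $M$ which is relatively compact in the common domain of the elements of $\fl$, and all of whose components meet $M$. Put $d(z):=\min\{1,\dist(z,M_\C\setminus\Omega)\}$. For $k\in\N=\{1,2,\dots\}$ and $X\in\fl$ define
\[
N_k(X):=\sup_\Omega d^{k-1}|X|,\qquad |X|_k:=\max\{\norm X_\infty,\ e^{-k}N_k(X)\}.
\]
A field with $|X|_k\leq1$ plays the role of a bounded polynomial of degree $k$. For $0<\theta\leq1$ let $\fh_\theta$ be the space of all sums
\[
X=\sum_{i=1}^\infty X_i\qquad\text{with }X_i\in\fl,\quad k_i\in\N,\quad\sum_ie^{\theta k_i}|X_i|_{k_i}<\infty .
\]
Let $\norm X_\theta$ be the infimum of the last sum over all such representations. Then $\norm X_\infty\leq\norm X_\sigma\leq\norm X_\theta$ for $0<\sigma\leq\theta$. Absolutely convergent series converge in $\fh_\theta$, so $\fh_\theta$ is a Banach space, and $\fl$ is dense in it. We put $\fh:=\bigcup_{\theta>0}\fh_\theta$, with the inductive limit topology, and let $\fh_0$ be the closure of $\fl$ in $L^2$.
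\end{setup}

\begin{lem}\label{lem:scale}
The following hold with constants independent of $\theta,\ve,\lambda$.
\begin{enumerate}
\item Each $X\in\fh_\theta$ is holomorphic and bounded by $C\norm X_\theta$ on $\{\dist(\cdot,M)<c\theta\}$. In particular, the inclusion $\fh\to\fg$ is continuous.
\item $\norm{[X,Y]}_{\theta-\ve}\leq C\ve^{-1}\norm X_\theta\norm Y_\theta$ for $0<\ve<\theta$.
\item If $\lambda\geq1$, $\norm X_\infty\leq1$ and $\norm X_1\leq e^\lambda$, then $\norm X_\theta\leq Ce^{\theta\lambda}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $X\in\fl$ with $|X|_k\leq1$. On a fixed neighbourhood of $M$ the function $d$ is bounded below, so $|X|\leq e^{Ck}$ there. Lemma \ref{lem:bern} yields $|X(z)|\leq Ce^{Ck\dist(z,M)}$ near $M$, which proves (a). It also yields $\norm X_{C^1(M)}\leq Ck$.

(b) Let $X,Y\in\fl$, $k,l\in\N$ and $z\in\Omega$. On the ball of radius $d(z)/(k+l)$ around $z$ we have $d^{-(k+l-2)}\leq e\,d(z)^{-(k+l-2)}$. Cauchy's estimate on this ball gives $N_{k+l}([X,Y])\leq C(k+l)N_k(X)N_l(Y)$. Together with the $C^1$-bound we obtain
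\[
|[X,Y]|_{k+l}\leq C(k+l)|X|_k|Y|_l .
\]
Since $(k+l)e^{-\ve(k+l)}\leq\ve^{-1}$, the assertion follows by summation.

(c) Write $X=\sum X_i$ with $\sum e^{k_i}|X_i|_{k_i}\leq2e^\lambda$, and let $m=\lceil\lambda\rceil$. The sum of the terms with $k_i>m$ has $\theta$-norm at most $2e^{\theta\lambda}$ and supremum norm at most $2$. Among the other terms choose finitely many such that the remaining ones satisfy $\sum e^{k_i}|X_i|_{k_i}\leq1$. The sum $X'\in\fl$ of the chosen terms satisfies $\norm{X'}_\infty\leq4$ and $N_m(X')\leq\sum N_{k_i}(X_i)\leq2e^\lambda$. Thus $|X'|_m\leq4$ and $\norm X_\theta\leq2e^{\theta\lambda}+1+4e^{\theta m}$.
\end{proof}

\begin{prop}\label{prop:basis}
There are an orthonormal basis $(e_j)$ of $\fh_0$ (possibly finite), contained in $\fh_1$, and numbers $1\leq\lambda_1\leq\lambda_2\leq\cdots$ with $\lambda_j\geq cj^{1/n}$, such that for all $0<\theta\leq1$ and $x\in\fh_\theta$
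\begin{equation}\label{eq:basis}
\norm{e_j}_\theta\leq C\lambda_j^{n+1}e^{\theta\lambda_j},\qquad|x_j|\leq C\lambda_j^{n+1}e^{-\theta\lambda_j}\norm x_\theta .
\end{equation}
Here $x_j:=\langle x,e_j\rangle$, and $C$ does not depend on $\theta$.
\end{prop}

\begin{proof}
Consider on $\fl$ the Hilbert norms given by
\[
q_k(X)^2:=e^{2k}\norm X_0^2+\int_\Omega d^{2k}|X|^2 .
\]
Clearly $q_k(X)\leq Ce^k|X|_k$. Conversely, the mean value inequality on balls of radius $d(z)/(k+1)$ gives $N_{k+n+1}(X)\leq Ck^nq_k(X)$. If $q_k(X)=e^k$, then Lemma \ref{lem:bern} (b) applies with $a=Ck$ and gives $\norm X_\infty\leq Ck^{n/2}$. Hence
\[
\norm X_1\leq e^{k+n+1}|X|_{k+n+1}\leq Ck^nq_k(X)\qquad(X\in\fl).
\]
Let $\mathcal H$ be the Hilbert direct sum, over $k\in\N$, of the completions of $(\fl,k^{n+1}q_k)$. By the Cauchy--Schwarz inequality, summing the components defines a bounded operator $J\colon\mathcal H\to\fh_1$.

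Now regard $J$ as an operator $\mathcal H\to\fh_0$; it has dense range. The image of the unit ball is uniformly bounded on a fixed complex neighbourhood of $M$. Cutting $M$ into finitely many small pieces and taking Taylor polynomials of degree $m$ on each, we approximate $J$ up to $Ce^{-m}$ by $L^2$-valued operators of rank at most $Cm^n$. So $J$ is compact. After rescaling the norm of $\mathcal H$, its non-zero singular values are $e^{-\lambda_j}$ with $\lambda_j$ as asserted. Write
\[
Jw=\sum_je^{-\lambda_j}\langle w,f_j\rangle e_j
\]
with orthonormal systems $(f_j)$ and $(e_j)$. Then $(e_j)$ is a basis of $\fh_0$.

As $e_j=e^{\lambda_j}Jf_j$, we have $\norm{e_j}_1\leq Ce^{\lambda_j}$. Lemma \ref{lem:bern} (b) gives $\norm{e_j}_\infty\leq C\lambda_j^{n/2}$, and Lemma \ref{lem:scale} (c) gives the first inequality in \eqref{eq:basis}.

If $X\in\fl$ and $|X|_k\leq1$, then $X=Jw$ with $\norm w\leq Ck^{n+1}e^k$. Therefore
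\[
|\langle X,e_j\rangle|\leq C\min\{1,k^{n+1}e^{k-\lambda_j}\}\leq C\lambda_j^{n+1}e^{\theta(k-\lambda_j)},
\]
as one sees by distinguishing $k\geq\lambda_j$ and $k<\lambda_j$. Summation yields the second inequality.
\end{proof}

\begin{setup}
Put $p:=3n+2$ and $\lambda_0:=0$. From $\lambda_j\geq cj^{1/n}$ we get
\begin{equation}\label{eq:sum}
\sum_j\lambda_j^{2n+2}e^{-\ve\lambda_j}\leq C\ve^{-p}\qquad(0<\ve\leq1).
\end{equation}
With \eqref{eq:basis} this gives, for $0<\sigma<\theta\leq1$ and $j\geq0$,
\begin{equation}\label{eq:tail}
\sum_{i>j}|x_i|\norm{e_i}_\sigma\leq C(\theta-\sigma)^{-p}e^{-(\theta-\sigma)\lambda_j/2}\norm x_\theta .
\end{equation}
Thus $x=\sum x_je_j$ in $\fh_\sigma$, and the inclusion $\fh_\theta\to\fh_\sigma$ is compact. So $\fh$ is a Silva space with Schauder basis $(e_j)$. By Lemma \ref{lem:scale} (b) it is a topological Lie algebra.
\end{setup}

The following criterion for membership in $\fh$ will be used in Section \ref{sec:closed}.

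\begin{lem}\label{lem:approx}
Given $\theta$ and $L\geq1$, there are $\sigma,C>0$ with the following property. If $X\in L^2$ and $X_k\in\fh_\theta$ satisfy $\norm{X_k}_\theta\leq Le^{Lk}$ and $\norm{X-X_k}_0\leq Le^{-k}$ for all $k\in\N$, then $X\in\fh_\sigma$ and $\norm X_\sigma\leq C$.
\end{lem}

\begin{proof}
We have $X\in\fh_0$, and \eqref{eq:basis} gives $|\langle X,e_j\rangle|\leq Le^{-k}+Ce^{Lk-\theta\lambda_j/2}$. For $k=\lceil\theta\lambda_j/(4L)\rceil$ this is at most $Ce^{-\theta\lambda_j/(4L)}$. Take $\sigma=\theta/(8L)$.
\end{proof}

\section{Canonical coordinates of the second kind}\label{sec:coord}

We now work inside $G$, which is regular by \cite[Theorem B]{DS}. Our aim is to show that $\Phi$ parametrises all curves in $G$ which start at $\one$ and move in directions from $\fh$, for a short time.

\begin{setup}
For smooth curves $g,h$ in $G$ and $v$ in $\fg$ we have the standard formulae (see \cite[Section 38]{KM97})
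\begin{equation}\label{eq:rules}
\delta(gh)=\Ad(h)^{-1}\delta g+\delta h,\qquad\delta(h^{-1})=-\Ad(h)\delta h,\qquad(\Ad(h)v)'=\Ad(h)(v'+[\delta h,v]).
\end{equation}
Let $\Gamma(\theta,R)$ be the set of endpoints $g(1)$ of continuous, piecewise smooth curves $g\colon[0,1]\to G$ such that $g(0)=\one$, $\delta g$ is piecewise continuous in $\fh_\theta$, and $\int_0^1\norm{\delta g}_\theta\,dt\leq R$. These sets are stable under inversion, and $\Gamma(\theta,R)\Gamma(\theta,R')=\Gamma(\theta,R+R')$.
\end{setup}

\begin{lem}\label{lem:Ad}
\begin{enumerate}
\item There is $C_0>0$ such that for $0<\ve<\theta\le 1$, $R\leq\ve/C_0$ and $g\in\Gamma(\theta,R)$
\[
\norm{\Ad(g)Y-Y}_{\theta-\ve}\leq C_0\ve^{-1}R\norm Y_\theta\qquad(Y\in\fh_\theta).
\]
\item For all $\theta,R,\sigma$ there is $\sigma'>0$ such that the operators $\Ad(g)$, $g\in\Gamma(\theta,R)$, are uniformly bounded from $\fh_\sigma$ to $\fh_{\sigma'}$.
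\end{enumerate}
\end{lem}

\begin{proof}
As $\fh_\theta$ embeds continuously into the $C^1$-vector fields, Gronwall's inequality shows that the operators $\Ad(g)$, $g\in\Gamma(\theta,R)$, are uniformly bounded for $\norm{\cdot}_0$.

(a) Let $g(t)$ be a curve as above, and $u=\delta g$. Iterating the identity $\Ad(g(t))Y=Y+\int_0^t\Ad(g(s))[u(s),Y]\,ds$ produces the terms
\[
\int_{1>s_1>\dots>s_m>0}\ad u(s_m)\cdots\ad u(s_1)Y\,ds .
\]
Apply Lemma \ref{lem:scale} (b) $m$ times, each time with loss $\ve/m$. The norm of the $m$-th term in $\fh_{\theta-\ve}$ is then at most $(CmR/\ve)^m\norm Y_\theta/m!\leq(eCR/\ve)^m\norm Y_\theta$. For $C_0=2eC$ the remainders tend to $0$ in $L^2$, and the sum over $m\geq1$ satisfies the asserted bound.

(b) Writing $g$ as a product of a bounded number of factors, we may assume $R\leq\theta/(2C_0)$. The numbers $|\langle\Ad(g)e_j,e_i\rangle|$ are bounded by $C$. By (a) and \eqref{eq:basis} they are also bounded by $Ce^{2\theta\lambda_j-\theta\lambda_i/4}$. So they are bounded by $Ce^{s(2\theta\lambda_j-\theta\lambda_i/4)}$ for each $0<s\leq1$. If $2s\theta<\sigma$ and $\sigma'<s\theta/4$, then
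\[
\sum_{i,j}|y_j|\,|\langle\Ad(g)e_j,e_i\rangle|\,\norm{e_i}_{\sigma'}\leq C\norm y_\sigma .\qedhere
\]
\end{proof}

\begin{setup}[The group $H$]\label{setup:H}
Put $H:=\evol(C^\infty([0,1],\fh))\subseteq G$. A smooth curve $h$ in $G$ is called an \emph{$\fh$-curve} if it meets $H$ and $\delta h$ is a smooth curve in $\fh$. On a compact interval such a curve stays in some $\Gamma(\theta,R)$. If $v$ is smooth in $\fh$, then by \eqref{eq:rules} and Lemma \ref{lem:Ad} (b) all derivatives of $\Ad(h)^{\pm1}v$ are locally bounded in $\fh$. So these curves are smooth in $\fh$, by \ref{app:silva} (c). Now \eqref{eq:rules} shows that $H$ is a subgroup of $G$, that $\fh$-curves lie in $H$, and that pointwise products and inverses of $\fh$-curves are $\fh$-curves.
\end{setup}

\begin{setup}[The map $\Phi$]
Let $\varphi_j\geq0$ be rescaled copies of a smooth bump function, with integral $1$ and support in $\left]1-\frac1j,1-\frac1{j+1}\right[$. Each derivative of $\varphi_j$ grows at most polynomially in $\lambda_j$. By \eqref{eq:basis}, $x\mapsto\sum x_j\varphi_je_j$ is a continuous linear map $\fh\to C^\infty([0,1],\fh)$. Hence
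\[
\Phi(x):=\evol\Big(\sum_jx_j\varphi_je_j\Big)=\lim_{m\to\infty}\exp(x_1e_1)\cdots\exp(x_me_m)
\]
defines a smooth map $\fh\to G$ with values in $H$. Put
\[
\Phi_j(x):=\Phi\Big(\sum_{i>j}x_ie_i\Big),\qquad\xi_j(x):=\Ad(\Phi_j(x))^{-1}e_j .
\]
The left logarithmic derivative of $\Phi$ at $x$ is the continuous linear map $\Xi(x)\colon\fh\to\fg$, $y\mapsto\sum y_j\xi_j(x)$. Moreover,
\begin{equation}\label{eq:translate}
\Phi_j(x+z)=\Phi_j(x)\exp(z_{j+1}\xi_{j+1}(x))\exp(z_{j+2}\xi_{j+2}(x))\cdots .
\end{equation}
If only finitely many $z_i$ are non-zero, this follows from $\exp(z_ie_i)\Phi_i(x)=\Phi_i(x)\exp(z_i\xi_i(x))$. The general case follows by continuity.
\end{setup}

The next lemma says that $\Xi(x)-1$ is a smoothing operator.

\begin{lem}\label{lem:frame}
For each bounded set $B\subseteq\fh$ there are $\eta,C>0$ such that $\norm{\xi_j(x)-e_j}_\eta\leq Ce^{-\eta\lambda_j}$ for all $x\in B$ and all $j$.
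\end{lem}

\begin{proof}
The set $B$ is bounded in some $\fh_\theta$. By \eqref{eq:tail}, $\Phi_j(x)\in\Gamma(\theta/2,Ce^{-\theta\lambda_j/4})$. For large $j$, Lemma \ref{lem:Ad} (a) gives
\[
\norm{\xi_j(x)-e_j}_{\theta/32}\leq Ce^{-\theta\lambda_j/4}\norm{e_j}_{\theta/16}\leq Ce^{-\theta\lambda_j/8}.
\]
Lemma \ref{lem:Ad} (b) takes care of the finitely many other indices.
\end{proof}

\begin{setup}[The chart domain]\label{setup:U}
By Lemma \ref{lem:frame}, $\Delta(x):=\Xi(x)-1$ extends to a bounded operator $\fh_0\to\fh_\eta$, with $\eta$ depending on $x$. As an operator on $\fh_0$ it depends norm continuously on $x\in\fh$, since each $\xi_j$ is continuous into $L^2$ and $\sum_j\norm{\xi_j(x)-e_j}_0$ converges uniformly on bounded sets.

As a map into $L^2$, $\Phi$ has the derivative $y\mapsto T(\Phi(x))\circ\Xi(x)y$. Hence there is a convex open $0$-neighbourhood $U\subseteq\fh$ on which $\Delta(x)$ has norm at most $\frac12$ on $\fh_0$ and $\norm{d\Phi(x)y-y}_0\leq\frac12\norm y_0$. Integration along segments gives
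\begin{equation}\label{eq:inj}
\norm{\Phi(x)-\Phi(x')}_0\geq\tfrac12\norm{x-x'}_0\qquad(x,x'\in U).
\end{equation}
In particular, $\Phi|_U$ is injective; we write $\Phi^{-1}$ for its inverse. For $x\in U$ the operator $\Xi(x)$ is invertible on $\fh_0$, and $\Xi(x)^{-1}=1-\Delta(x)\Xi(x)^{-1}$. Consequently $\Xi(x)$ and $\Xi(x)^{-1}$ are bounded on $\fh_\sigma$, uniformly for $0<\sigma\leq\eta$. We denote the operator norm on $\fh_\sigma$ by $\norm{\cdot}_{\sigma\to\sigma}$.
\end{setup}

\begin{lem}\label{lem:key}
Let $p':=2p+1$. For each $A\geq1$ there is $C>0$ with the following property. Let $x\in\fh$ and $0<\ve<\theta\leq1$, and assume $\norm{\Xi(x)}_{\sigma\to\sigma}\leq A$ for all $0<\sigma\leq\theta$. If $\norm z_\theta\leq\ve^{p'}/C$, then
\[
\norm{\Xi(x+z)-\Xi(x)}_{\sigma\to\sigma}\leq C\ve^{-p'}\norm z_\theta\qquad\text{for all }0<\sigma\leq\theta-\ve .
\]
\end{lem}

\begin{proof}
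Put $\tau=\sigma+\ve/8$. We have $\norm{\xi_i(x)}_\tau\leq A\norm{e_i}_\tau$. The infinite product $g_j$ in \eqref{eq:translate} equals $\evol(\sum_{i>j}z_i\varphi_i\xi_i(x))$. By \eqref{eq:tail} it lies in $\Gamma(\tau,C\ve^{-p}e^{-\ve\lambda_j/4}\norm z_\theta)$. Since $\xi_j(x+z)=\Ad(g_j)^{-1}\xi_j(x)$, Lemma \ref{lem:Ad} (a) and \eqref{eq:basis} give
\[
\norm{\xi_j(x+z)-\xi_j(x)}_\sigma\leq C\ve^{-p-1}\norm z_\theta\,\lambda_j^{n+1}e^{(\sigma-\ve/8)\lambda_j}.
\]
Multiply by $|y_j|\leq C\lambda_j^{n+1}e^{-\sigma\lambda_j}\norm y_\sigma$ and sum over $j$, using \eqref{eq:sum}.
\end{proof}

We come to the Newton iteration. It is carried out on curves in $\fh$, so no projection of $\fg$ onto $\fh$ is needed.

\begin{prop}\label{prop:newton}
Let $x\in U$ and let $\theta>0$ be sufficiently small. There are $c,C>0$ with the following property. If $u\in C^\infty([0,1],\fg)$ is continuous into $\fh_\theta$ and $\rho:=\sup\norm u_\theta\leq c$, then there is $z\in\fh_{\theta/2}$ with $x+z\in U$ and
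\[
\Phi(x+z)=\Phi(x)\evol(u),\qquad\Big\lVert z-\Xi(x)^{-1}\int_0^1u\,dt\Big\rVert_{\theta/2}\leq C\rho^2 .
\]
\end{prop}

\begin{proof}
By \ref{setup:U} there is $A\geq1$ with $\norm{\Xi(x)^{\pm1}}_{\sigma\to\sigma}\leq A$ for $\sigma\leq\theta$. Put $\ve_m=2^{-m}\theta/16$, $\theta_0=\theta$ and $\theta_{m+1}=\theta_m-4\ve_m$. Then $\theta_m$ decreases to $\theta/2$. Starting from $x^{(0)}=x$ and $u_0=u$, we construct $x^{(m)}\in\fh$ and $u_m\in C^\infty([0,1],\fg)$, continuous into $\fh_{\theta_m}$, such that
\begin{equation}\label{eq:ind}
\Phi(x^{(m)})\evol(u_m)=\Phi(x)\evol(u),\qquad\norm{\Xi(x^{(m)})-\Xi(x)}_{\sigma\to\sigma}\leq\frac1{2A}\quad(\sigma\leq\theta_m).
\end{equation}
Write $\rho_m=\sup\norm{u_m}_{\theta_m}$. The constants below do not depend on $m$.\medskip

\textbf{Step 1: The iteration step.} Assume \eqref{eq:ind}, abbreviate $\ve=\ve_m$, and assume that $\ve^{-p'}\rho_m$ is below a sufficiently small constant. By the Neumann series, $\norm{\Xi(x^{(m)})^{\pm1}}_{\sigma\to\sigma}\leq2A$ for $\sigma\leq\theta_m$. Put
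\[
v:=\int_0^1u_m\,dt,\qquad z^{(m)}:=\Xi(x^{(m)})^{-1}v,\qquad x^{(m+1)}:=x^{(m)}+z^{(m)} .
\]
Then $\norm{z^{(m)}}_{\theta_m}\leq2A\rho_m$. For $s\in[0,1]$ consider the smooth curves
\[
\alpha(s):=\Phi(x^{(m)})^{-1}\Phi(x^{(m)}+sz^{(m)}),\qquad\beta(s):=\evol(su_m).
\]
By the formula for the derivative of $\evol$ (see \cite[Section 38]{KM97}), their logarithmic derivatives are
\[
\delta\alpha(s)=\Xi(x^{(m)}+sz^{(m)})z^{(m)},\qquad\delta\beta(s)=\int_0^1\Ad\big(\beta(s)^{-1}\Evol(su_m)(t)\big)u_m(t)\,dt .
\]
The argument of $\Ad$ lies in $\Gamma(\theta_m,\rho_m)$. By Lemma \ref{lem:key} and Lemma \ref{lem:Ad} (a), both $\delta\alpha$ and $\delta\beta$ differ from $v$ by at most $C\ve^{-p'}\rho_m^2$ in $\fh_{\theta_m-\ve}$. By compactness of the inclusions they are continuous into $\fh_{\theta_m-2\ve}$. Hence $\beta(s)^{-1}\alpha(s)\in\Gamma(\theta_m-2\ve,C\rho_m)$. Another application of Lemma \ref{lem:Ad} (a) shows that
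\[
u_{m+1}:=\delta(\alpha^{-1}\beta)=\delta\beta-\Ad(\beta^{-1}\alpha)\delta\alpha
\]
is bounded by $C\ve^{-p'}\rho_m^2$ in $\fh_{\theta_m-3\ve}$. Thus it is continuous into $\fh_{\theta_{m+1}}$. As $\evol(u_{m+1})=\alpha(1)^{-1}\beta(1)$, the first condition in \eqref{eq:ind} holds for $m+1$. Using Lemma \ref{lem:key} once more, we find a constant $C_1$ with
\begin{equation}\label{eq:quad}
\rho_{m+1}\leq C_12^{mp'}\rho_m^2,\qquad\norm{\Xi(x^{(m+1)})-\Xi(x^{(m)})}_{\sigma\to\sigma}\leq C_12^{mp'}\rho_m\quad(\sigma\leq\theta_{m+1}).
\end{equation}

\textbf{Step 2: Convergence.} The numbers $r_m:=C_12^{(m+1)p'}\rho_m$ satisfy $r_{m+1}\leq r_m^2$, so $r_m\leq r_0^{2^m}$ as long as the construction goes on. If $\rho$ is small, then $\sum_mr_0^{2^m}$ is small. By \eqref{eq:quad} and induction, the smallness assumption of Step 1 and the second condition in \eqref{eq:ind} then hold for all $m$.

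The series $z=\sum_mz^{(m)}$ converges in $\fh_{\theta/2}$, and $\norm{z-z^{(0)}}_{\theta/2}\leq C\rho^2$. For small $\rho$ we have $x+z\in U$. Finally, $\sup\norm{u_m}_\infty\to0$, so $\evol(u_m)$ tends to the identity uniformly on $M$. Passing to the limit in \eqref{eq:ind} gives $\Phi(x+z)=\Phi(x)\evol(u)$.
\end{proof}

\begin{prop}\label{prop:lift}
\begin{enumerate}
\item If $\gamma$ is a smooth curve in $U$, then $\Phi\circ\gamma$ is an $\fh$-curve.
\item If $h$ is an $\fh$-curve, then the set of $t$ with $h(t)\in\Phi(U)$ is open, and $\Phi^{-1}\circ h$ is smooth on it.
\end{enumerate}
\end{prop}

\begin{proof}
Let $F$ be the Silva space of all sequences $a=(a_j)$ in $\fh$ such that $\sup_je^{\eta\lambda_j}\norm{a_j}_\eta<\infty$ for some $\eta>0$. For $a\in F$, $y\in\fh_0$ and $z\in\fh$ put
\[
\Delta_ay:=\sum_jy_ja_j,\qquad Q(a,z)_j:=\Big[e_j+a_j,\ \sum_{i>j}z_i(e_i+a_i)\Big].
\]
The first formula defines a bounded bilinear map $F\times\fh_0\to\fh$. Suppose that $a$ and $z$ are bounded in the steps with index $\eta$. By \eqref{eq:tail}, the second entry of the bracket is $O(e^{-\eta\lambda_j/4})$ in $\fh_{\eta/2}$. The first entry is $O(e^{\eta\lambda_j/8})$ in $\fh_{\eta/16}$. So $Q(a,z)$ is bounded in the step of $F$ with index $\eta/32$. Thus $Q\colon F\times\fh\to F$ is a bounded polynomial map, and hence smooth.

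Let $\gamma$ be a continuous curve in $U$, and put $a(t):=(\xi_j(\gamma(t))-e_j)_j$. By Lemma \ref{lem:frame} and \ref{app:silva} (c), $a$ is a continuous curve in $F$. If $\gamma$ is $C^1$, differentiation of $\xi_j=\Ad(\Phi_j)^{-1}e_j$ gives
\begin{equation}\label{eq:aode}
a'=Q(a,\gamma')
\end{equation}
in each component. The right hand side is continuous in $F$, so integration shows that \eqref{eq:aode} holds in $F$.

(a) If $\gamma$ is smooth, then so is $a$, by \eqref{eq:aode} and induction. Hence $\delta(\Phi\circ\gamma)=\gamma'+\Delta_a\gamma'$ is smooth in $\fh$.

(b) Let $h(t_0)=\Phi(x)$ with $x\in U$. Apply Proposition \ref{prop:newton} to $u(s)=(t-t_0)\,\delta h(t_0+s(t-t_0))$. It shows that $h(t)\in\Phi(U)$ for $t$ near $t_0$, and that $\gamma=\Phi^{-1}\circ h$ is differentiable at $t_0$ with derivative $\Xi(x)^{-1}\delta h(t_0)$. As $t_0$ was arbitrary, $\gamma$ is continuous and
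\begin{equation}\label{eq:gode}
\gamma'=\delta h-\Delta_a(1+\Delta_a)^{-1}\delta h .
\end{equation}
Here the inverse is taken in the Banach algebra of bounded operators on $\fh_0$. So the right hand side is a smooth $\fh$-valued function of $(t,a)$. Thus $\gamma$ is $C^1$, and \eqref{eq:aode} applies. Induction with \eqref{eq:aode} and \eqref{eq:gode} shows that $a$ and $\gamma$ are smooth.
\end{proof}

\section{The Lie group structure and its regularity}

In this section we complete the proof of Theorem A.

\begin{prop}\label{prop:group}
The maps $U\to H$, $x\mapsto g\Phi(x)$, for $g\in H$, turn $H$ into a connected Lie group with Lie algebra $\fh$. Its smooth curves are the $\fh$-curves, and the inclusion $H\to G$ is smooth.
\end{prop}

\begin{proof}
The maps are injective by \eqref{eq:inj}. Let $g\in H$. By Proposition \ref{prop:lift}, the set $\{x\in U\mid g\Phi(x)\in\Phi(U)\}$ has open preimage under each smooth curve, and $x\mapsto\Phi^{-1}(g\Phi(x))$ maps smooth curves to smooth curves. By \ref{app:silva} (b), the set is open and the map is smooth. So we have a smooth atlas. The inclusion into $G$ is smooth, whence $H$ is Hausdorff.

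By Proposition \ref{prop:lift} the smooth curves in $H$ are the $\fh$-curves. In particular, $H$ is connected. The group operations preserve smooth curves by \ref{setup:H}, so they are smooth by \ref{app:silva} (b). Since $\Xi(0)$ is the inclusion $\fh\to\fg$, the Lie algebra of $H$ is $\fh$.
\end{proof}

\begin{thm}\label{thm:regular}
The Lie group $H$ is regular.
\end{thm}

\begin{proof}
For $u\in C^\infty([0,1],\fh)$ the curve $\Evol(u)$ is smooth in $H$, by Proposition \ref{prop:group}. It remains to prove that $\evol$ is smooth as a map into $H$. From \eqref{eq:rules} we have
\begin{equation}\label{eq:add}
\evol(v+w)=\evol\big(\Ad(\Evol v)w\big)\evol(v).
\end{equation}

\textbf{Step 1: Continuity.} Fix $u$, continuous into $\fh_\theta$ say, and put $\theta_m=\theta/m$. Let $V_0\subseteq H$ be an identity neighbourhood, and choose identity neighbourhoods $V_m$ with $V_mV_m\subseteq V_{m-1}$. By Lemma \ref{lem:Ad} (b) and Proposition \ref{prop:newton} (with $x=0$), there are $0<r_m\leq1$ such that
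\[
\evol(\Ad(\Evol v)w)\in V_m
\]
for all $v,w\in C^\infty([0,1],\fh)$ which are continuous into $\fh_{\theta_m}$ and satisfy $\sup\norm{v-u}_{\theta_m}\leq2m$ and $\sup\norm w_{\theta_m}\leq2r_m$.

The finite sums $\sum X_m$ with $\norm{X_m}_{\theta_m}<r_m$ form a $0$-neighbourhood $O\subseteq\fh$. Let $w$ be a smooth curve with values in $O$. It is continuous into some $\fh_{\theta_l}$. Choose a finite smooth partition of unity $(\chi_\nu)$ on $[0,1]$ and points $t_\nu$ with $\sup\norm{w-\sum\chi_\nu w(t_\nu)}_{\theta_l}\leq r_l$. Decompose each $w(t_\nu)\in O$, and add the error to the $l$-th summand. This gives $w=w_1+\dots+w_m$, where $w_i$ is smooth in $\fh$, continuous into $\fh_{\theta_i}$, and bounded there by $2r_i$. By \eqref{eq:add},
\[
\evol(u+w)\in V_m\cdots V_1\evol(u)\subseteq V_0\evol(u).
\]

\textbf{Step 2: Smoothness.} Proposition \ref{prop:newton} gives $\Phi^{-1}(\evol(sw))=s\int_0^1w\,dt+O(s^2)$. By \eqref{eq:add}, $\evol$ has a derivative at $u$ in each direction $w$, and its right translate to $\one$ is
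\begin{equation}\label{eq:der}
\int_0^1\Ad(\Evol(u)(t))w(t)\,dt .
\end{equation}
Suppose that $\evol$ is $C^r$; for $r=0$ this is Step 1. Then $(u,t)\mapsto\Evol(u)(t)=\evol(t\,u(t\,\cdot))$ is $C^r$. The adjoint action of the Lie group $H$ is smooth, so \eqref{eq:der} is $C^r$ in $(u,w)$. Hence $\evol$ is $C^{r+1}$.
\end{proof}

Proposition \ref{prop:group} and Theorem \ref{thm:regular}, together with Section \ref{sec:completion}, prove Theorem A.

\section{Closed subalgebras and closed subgroups}\label{sec:closed}

Let $\fk\subseteq\fg$ be a closed subalgebra and $K=\evol(C^\infty([0,1],\fk))$.

\begin{setup}[The groups $H_m$]\label{setup:Hm}
Choose a fundamental sequence $(\Omega_m)$ of open neighbourhoods of $M$ in $M_\C$, such that $\Omega_{m+1}$ is relatively compact in $\Omega_m$ and all components meet $M$. Let $\fl_m$ be the Lie algebra of all $X\in\fk$ which extend holomorphically to $\Omega_m$. Our construction, applied to $\fl_m$ and $\Omega=\Omega_{m+1}$, gives a regular Lie group $H_m$ with Lie algebra $\fh^m$. As $\fk$ is closed, $\fh^m\subseteq\fk$.

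The weight $d$ of $\Omega_{m+1}$ is bounded below on $\Omega_{m+2}$. So there is $L\in\N$ such that, on $\fl_m$, the norm $|\cdot|_{Lk}$ of the $(m+1)$-st construction is dominated by the norm $|\cdot|_k$ of the $m$-th. Hence $\fh^m_\theta$ is continuously included in $\fh^{m+1}_{\theta/L}$. It follows that $H_m\subseteq H_{m+1}$. This inclusion preserves smooth curves and is therefore smooth.

Finally, each bounded subset of $\fk$ is uniformly bounded on some $\Omega_m$, and is then bounded in $\fh^m_1$. In particular, $\fk=\bigcup_m\fh^m$.
\end{setup}

\begin{lem}\label{lem:factor}
Each $u\in C^\infty([0,1],\fk)$ is a smooth curve in some $\fh^m$. Hence $K=\bigcup_mH_m$.
\end{lem}

\begin{proof}
The image of $u$ is bounded in some $\fh^m_1$. Let $r\in\N$. The $r$-th one-sided difference quotients of $u$ with step $e^{-k}/(2r)$ are $O(e^{rk})$ in $\fh^m_1$. They approximate $u^{(r)}(t)$ up to $O(e^{-k})$ in $L^2$, uniformly in $t$. By Lemma \ref{lem:approx}, $u^{(r)}$ is bounded in $\fh^m$. Now apply \ref{app:silva} (c).
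\end{proof}

It remains to exclude that $K$ contains smooth curves transversal to $\fk$.

\begin{prop}\label{prop:initial}
If $h$ is a smooth curve in $G$ with image in $K$, then $\delta h$ takes its values in $\fk$.
\end{prop}

\begin{proof}
Each $H_m$ is generated by a chart domain, and open subsets of Silva spaces are $\sigma$-compact. Hence $H_m$ is $\sigma$-compact. So $K$ is covered by countably many sets $g\Phi(B)$, where $\Phi\colon U\to H_m$ is the parametrisation of some $H_m$, $g\in H_m$, and $B\subseteq U$ is compact. These sets are closed in $G$. By Baire's theorem, each open interval contains an open interval $I$ which $h$ maps into one of them. As $\fk$ is closed, it suffices to show $\delta h(t_0)\in\fk$ for $t_0\in I$.

After a left translation, $h=\Phi\circ\gamma$ on $I$, with $\gamma(I)\subseteq B$. Put $x=\gamma(t_0)$ and $y(s)=\gamma(t_0+s)-x$. The set $B$ is bounded in some $\fh^m_\theta$, and $\norm{y(s)}_0\leq C|s|$ by \eqref{eq:inj}. Therefore
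\[
|y(s)_j|\leq C\min\{|s|,e^{-\theta\lambda_j/2}\}\leq C|s|^{3/4}e^{-\theta\lambda_j/8},\qquad\text{whence}\qquad\norm{y(s)}_{\theta/16}\leq C|s|^{3/4}.
\]
Taylor's formula for the smooth map $\Phi\colon\fh^m_{\theta/16}\to L^2$ of Banach spaces gives
\[
h(t_0+s)-h(t_0)=T(h(t_0))\circ\Xi(x)y(s)+O(|s|^{3/2}).
\]
The left hand side equals $s\,T(h(t_0))\circ\delta h(t_0)+O(s^2)$. Consequently
\[
\norm{\delta h(t_0)-s^{-1}\Xi(x)y(s)}_0\leq C|s|^{1/2}.
\]
The vectors $s^{-1}\Xi(x)y(s)$ are $O(|s|^{-1})$ in a fixed step of $\fh^m$. Taking $s=ce^{-2k}$, we conclude from Lemma \ref{lem:approx} that $\delta h(t_0)\in\fh^m\subseteq\fk$.
\end{proof}

Theorem B follows from \ref{setup:Hm}, Lemma \ref{lem:factor} and Proposition \ref{prop:initial}, since the smooth curves in $H_m$ are the $\fh^m$-curves. We turn to Theorem C. The following condition is a variant of Vogt's invariant $(\underline{\mathrm{DN}})$ for the dual space.

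\begin{defn}\label{def:runge}
A Silva space $E$ has the \emph{Runge property} if there is a bounded absolutely convex set $B\subseteq E$ as follows: for each $X\in E$ there are $L>0$ and $X_k\in Le^{Lk}B$ such that the sequence $(e^k(X-X_k))_{k\in\N}$ is bounded in $E$.
\end{defn}

This property passes to images under continuous linear surjections.

\begin{thm}\label{thm:runge}
If $\fk$ has the Runge property, then $K$ is a regular Lie group with Lie algebra $\fk$. Its smooth curves are the smooth curves in $G$ with image in $K$.
\end{thm}

\begin{proof}
The set $B$ is bounded in some $\fh^m_1$, so $\fk=\fh^m$ by Lemma \ref{lem:approx}. The two topologies agree by the open mapping theorem. Thus $K=H_m$. The last assertion follows from Propositions \ref{prop:group} and \ref{prop:initial}.
\end{proof}

\begin{proof}[Proof of Theorem C]
We verify the Runge property. In case (a), choose $X_1,\dots,X_r\in\fk$ spanning all tangent spaces, and apply Lemma \ref{lem:elliptic} to $L_i=\ad X_i$ and $E=\fk$. In particular $\fg$ has the Runge property, and (b) follows by applying a projection. The same lemma, with spanning analytic vector fields on $M'$ as the $L_i$, shows that $C^\omega(M',\R^r)$ has the Runge property. This gives (d).

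In case (c), the ring $C^\omega(M,\R)$ is Noetherian \cite{Fri} and $\fg$ is a finitely generated module over it. So $\fk$ is finitely generated and (d) applies.
\end{proof}

Already for $\fk=\fg$ we learn something about $\Diffw$: a suitable infinite product of one-parameter groups is a chart around the identity. We close with the application to subgroups.

\begin{cor}\label{cor:closed}
Let $S\subseteq\Diffw$ be a closed subgroup. Then $\fs:=\{X\in\fg\mid\exp(\R X)\subseteq S\}$ is a closed subalgebra, and the smooth path component of $\one$ in $S$ is an ascending union of regular Lie groups. If $\fs$ has the Runge property, e.g.\ if it is transitive, then $S$ is a regular Lie group with Lie algebra $\fs$, whose smooth curves are the smooth curves in $G$ with image in $S$.
\end{cor}

\begin{proof}
We use that $\evol$ is defined and continuous on $L^1([0,1],\fg)$ \cite[Theorem C]{Glo}. Let $h$ be a smooth curve in $G$ with image in $S$ and $h(0)=\one$. Then $h(s/k)^k=\evol(u_k)$, where $u_k(t)=s\,\delta h(s\{kt\}/k)$ and $\{\cdot\}$ is the fractional part. Since $u_k\to sh'(0)$ uniformly, $h'(0)\in\fs$. It follows that the closed set $\fs$ is a vector space. It is invariant under $\Ad(S)$, hence a subalgebra.

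Approximation by step functions shows that the group $K$ associated with $\fs$ lies in $S$. Conversely, each smooth curve in $S$ has its logarithmic derivative in $\fs$, so it lies in a left coset of $K$. Thus $K$ is the smooth path component of $\one$, and Theorem B applies.

If $\fs$ has the Runge property, transport the manifold structure of $K$ to its left cosets in $S$. The smooth curves of the resulting manifold are as stated, by Theorem \ref{thm:runge}. Hence the group operations are smooth, by \ref{app:silva} (b). The identity component $K$ is regular, and so is $S$.
\end{proof}

\appendix
\section{Silva spaces and invariant subspaces of elliptic operators}

\begin{setup}[Silva spaces]\label{app:silva}
A Silva space $E$ is the locally convex direct limit of an ascending sequence of Banach spaces, its steps, with compact inclusions. We use the following facts (see \cite{MV}, \cite[Section 4]{KM97} and \cite{GN}).
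\begin{enumerate}
\item $E$ is Hausdorff and complete. Each bounded set is bounded in some step, and hence relatively compact in the next. Closed subspaces and finite products of Silva spaces are Silva spaces. The open mapping and closed graph theorems hold for linear maps between Banach or Silva spaces.
\item The topology of $E$ is final with respect to the steps, and also with respect to the smooth curves. A map between manifolds modelled on Silva spaces is smooth if and only if it maps smooth curves to smooth curves. Bounded multilinear maps on products of Silva and Banach spaces are continuous.
\item Let $E\to E'$ be a continuous linear injection into a Hausdorff locally convex space. By (a), the two topologies agree on bounded subsets of $E$. So a curve which is locally bounded in $E$ and continuous in $E'$ is continuous in $E$. If a curve is smooth in $E'$, and it and all its derivatives are locally bounded in $E$, then it is smooth in $E$ by the fundamental theorem of calculus.
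\end{enumerate}
\end{setup}

The proof of the last lemma combines the theorem on elliptic iterates \cite{KN} with the uniqueness argument of Watson and Nevanlinna for asymptotic series.

\begin{lem}\label{lem:elliptic}
Let $V$ be a real analytic vector bundle of finite rank over a compact real analytic manifold $M'$. Let $L_1,\dots,L_r$ be first order differential operators on $V$ with analytic coefficients, such that $L_i(fY)=fL_iY+(Z_if)Y$ for vector fields $Z_i$ which span all tangent spaces. Then each closed subspace $E$ of the space $\Gamma^\omega(V)$ of analytic sections which is invariant under $D:=\sum L_i^2$ has the Runge property.
\end{lem}

\begin{proof}
We work with complexified sections and an $L^2$-norm $\norm{\cdot}_0$.\medskip

\textbf{Step 1: The semigroup.} The operator $D$ is elliptic, and $L_i+L_i^*$ has order $0$. With $b^2=\sum\norm{L_iY}_0^2$ we get, for $\re t>0$,
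\[
\re\langle tDY,Y\rangle\leq-(\re t)\,b^2+C|t|\,b\norm Y_0\leq C\frac{|t|^2}{\re t}\norm Y_0^2 .
\]
So $D$ generates a holomorphic semigroup $(e^{tD})_{\re t>0}$ on $L^2$, which is uniformly bounded on the disc $\mathbb D:=\{t\mid\re(1/t)>1\}$. Cauchy's estimate gives $\norm{De^{tD}}\leq C/t$ for $0<t\leq\frac12$. Hence $\norm{D^je^{tD}}\leq(Cj/t)^j$ for $j\geq1$.

For $A\geq1$ let $E_A$ be the Banach space of smooth sections $Y$ with
\[
\norm Y_{E_A}:=\sup_{j\geq0}\frac{\norm{D^jY}_0}{A^j(2j)!}<\infty .
\]
By Cauchy's estimates, each analytic section lies in some $E_A$. Conversely, for $Y\in E_A$ the series $\sum_j(-s^2D)^jY/(2j)!$ converges for small $|s|$ and is annihilated by the elliptic system $\partial_s^2+D$. So it is analytic, and hence so is $Y$. By the closed graph theorem, $E_A$ embeds continuously into the space of analytic sections. The operators $e^{tD}$, $t\in\mathbb D$, are uniformly bounded on each $E_A$. Since $(2j)!\geq j!\,j^j$, we also have
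\begin{equation}\label{eq:heat}
\norm{e^{tD}Y}_{E_1}\leq e^{C/t}\norm Y_0\qquad(0<t\leq\tfrac12).
\end{equation}
Fix $X\in E$ and $A$ with $X\in E_A$. From $(2j+2k)!\leq4^{j+k}(2j)!\,(2k)!$ and $(2k)!\leq(2k)^kk!$ we obtain
\begin{equation}\label{eq:iter}
\norm{D^kX}_{E_{4A}}\leq C\,k!\,(8Ak)^k\qquad(k\in\N).
\end{equation}

\textbf{Step 2: The semigroup preserves $E$.} Let $\phi$ be a continuous linear functional on $\Gamma^\omega(V)$ which vanishes on $E$, extended complex linearly. The function $f(t):=\phi(e^{tD}X)$ is bounded on $\mathbb D$, and holomorphic by \eqref{eq:heat}. As $\phi(D^jX)=0$ for all $j$, Taylor's formula and \eqref{eq:iter} give $|f(t)|\leq C(8Ak|t|)^k$ for all $k$. Choosing $k$ close to $1/(8eA|t|)$ yields $|f(t)|\leq Ce^{-c/|t|}$.

Thus $w\mapsto f(1/w)$ is holomorphic and bounded by $Ce^{-c|w|}$ on the half plane $\re w>1$. Such a function vanishes identically, by the Phragm\'en--Lindel\"of principle. The Hahn--Banach theorem shows $e^{tD}X\in E$ for $0<t<1$. This holds for every $X\in E$.\medskip

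\textbf{Step 3: The approximation.} For $k\in\N$ put $t=1/(8eAk)$ and
\[
X_k:=e^{tD}\sum_{j<k}\frac{(-tD)^jX}{j!}.
\]
Then $X_k\in E$ by Step 2. By \eqref{eq:iter} the sum is bounded in $L^2$, uniformly in $k$. So \eqref{eq:heat} gives $\norm{X_k}_{E_1}\leq Le^{Lk}$ for some $L$. Differentiating the defining expression with respect to $t$, we find
\[
X_k-X=\int_0^t\frac{(-s)^{k-1}}{(k-1)!}\,e^{sD}D^kX\,ds .
\]
Hence $\norm{X_k-X}_{E_{4A}}\leq C(8Akt)^k=Ce^{-k}$. The intersection $B$ of $E$ with the unit ball of $E_1$ therefore has the required property.
\end{proof}

\end{document}
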